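\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbb M}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\CC}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\g}{\mathfrak g}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fS}{\mathfrak S}
\newcommand{\ov}{\overline}
\newcommand{\NL}{\mathrm{NL}}
\newcommand{\QMod}{\mathrm{QMod}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\codim}{codim}
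\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}

\title{Quasi-modular forms from degenerating torus fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the genus 0 Gromov-Witten potentials of an abelian fibration over $\PP^1$ with irreducible singular fibers of torus rank one are quasi-modular forms divided by eta products, in every base degree. For the Gross-Popescu threefold of type $(1,8)$, this is a conjecture of Hosono and Takagi. We prove the same for a class of genus one fibrations over bases of any dimension, with no section and no bound on the degree of a multisection. In both cases the potential is a series of completed Noether-Lefschetz cycles. We show that such a series is quasi-modular, for weight two variations with arbitrary Hodge numbers, when the local monodromy satisfies a codimension inequality.
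\end{abstract}

\maketitle

\section{Introduction}\noindent
Let $X$ be a smooth complex projective variety. The space $\ov M_0(X,\alpha)$ of unpointed genus 0 stable maps carries a virtual class of dimension
$$c_1(X)\cdot\alpha+\dim X-3.$$
If $X$ is fibered in varieties with trivial canonical class, this dimension is the same for infinitely many $\alpha$. One expects the resulting power series to be determined by finitely many of its coefficients. We study this expectation when the fibers are complex tori.

\begin{defn}
A torus fibration is a flat morphism $\pi:X\to B$ of smooth projective varieties whose general fiber is a torsor under an abelian variety, together with a $\pi$-ample line bundle $\LL$.
\end{defn}\noindent
We do not ask for a section. Write $n$ for the relative dimension, $\Delta\subset B$ for the discriminant, and $N$ for the exponent of the polarization $\LL$ on a smooth fiber. For a nonzero class $\beta\in H_2(B,\Z)$, the relative potential is
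$$F_\beta(q)=\sum_{\pi_*\alpha=\beta}\pi_*\left[\ov M_0(X,\alpha)\right]^{vir}q^{\LL\cdot\alpha}\ \in\ H_*\left(\ov M_0(B,\beta),\Q\right)((q)).$$
For a Calabi-Yau threefold, its degree is the usual series of Gromov-Witten invariants.

When $n=1$ and there is a section, $F_\beta$ is conjectured to be a quasi-modular form divided by a power of the eta function; see Oberdieck-Pixton \cite{op}, who prove this numerically for the rational elliptic surface and the Schoen threefold. Further examples are treated in \cite{lho}. A version without a section was proposed in \cite{cks}, and it has been tested for $N\leq 5$ \cite{ps}. Greer \cite{greer} proposed to deduce quasi-modularity from the Noether-Lefschetz theory of the surfaces lying over curves in $B$, and carried this out when they are K3 surfaces.

For $n\geq2$, Oberdieck \cite{ober} has formulated conjectures for smooth families, and asks what happens at the boundary. Hosono and Takagi made a precise prediction in an example with singular fibers. Let $V_8\to\PP^1$ be the Calabi-Yau threefold of Gross and Popescu \cite{gp} fibered in $(1,8)$-polarized abelian surfaces. It is a small resolution of a nodal intersection of four quadrics in $\PP^7$, and we take for $\LL$ the hyperplane class.

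\begin{conj}\label{htconj}\cite{ht}
For $X=V_8$ and every $d\geq1$,
$$\deg F_{d[\PP^1]}(q)=\varphi(q)\cdot\prod_{j\geq1}(1-q^j)^{-8d},\qquad \varphi\in\Q[E_2,E_4,E_6]_{4d-4}.$$
\end{conj}\noindent
To describe the singular fibers that we allow, let $Y$ be the universal cover of the Tate curve over a disk. Its general fiber is $\C^*$, and its central fiber is an infinite chain of rational curves.

\begin{defn}
A singular fiber of a torus fibration over a curve is a scroll if it is irreducible, and a neighborhood of it is the quotient of $Y\times\C^{n-1}$ given by Mumford's construction \cite{mumford} in torus rank one.
\end{defn}\noindent
A scroll is obtained from a $\PP^1$-bundle over an abelian variety by gluing two sections with a translation. For $n=2$ these are the classical elliptic translation scrolls. They are the singular fibers of $V_8$, and of the abelian fibration on a general Horrocks-Mumford quintic \cite{bhm}. We consider two situations.\\\\
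{\bf Abelian case.} {\it $B=\PP^1$, the singular fibers are scrolls, and $X$ has no nonzero vertical vector field. The class $\beta$ has degree $d\geq 1$. If the rulings of the singular fibers have $\LL$-degrees $e_1,\dots,e_m$, we set}
$$w=\frac{md}{2}-2n,\qquad \mathsf E(q)=\prod_{i=1}^m\prod_{j\geq1}(1-q^{e_ij})^d.$$
{\bf Genus one case.} {\it $n=1$, and every singular fiber is a curve of Kodaira type $I_r$ or $II$. The line bundle $L=\pi_*\omega_{X/B}$ is nef, and no rational curve contained in $\Delta$ passes through a point with reducible fiber. The class $\beta$ has $k=L\cdot\beta>0$, and we set}
$$w=6k-2,\qquad \mathsf E(q)=\prod_{j\geq1}(1-q^{Nj})^{12k}.$$
In the genus one case, $\dim B$ and $N$ are arbitrary, and $\ov M_0(B,\beta)$ may be singular. Our main theorem covers both cases:

\begin{thm}\label{main}
There is a rational number $c$ such that
$$F_\beta(q)=q^c\cdot\frac{\varphi(q)}{\mathsf E(q)},\qquad \varphi\in H_*\left(\ov M_0(B,\beta),\Q\right)\otimes\QMod_w(\Gamma(8N)).$$
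\end{thm}\noindent
A quasi-modular form is the constant term, as a polynomial in $1/\mathrm{Im}(\tau)$, of an almost holomorphic modular form. In half-integral weight we use the theta multiplier. The proof gives a more precise level, which is one for $V_8$.

\begin{cor}\label{ht}
Conjecture \ref{htconj} holds.
\end{cor}\noindent
Our results are confined to genus 0 and torus rank one. In particular, we do not prove the higher genus conjectures of \cite{ht}, nor a holomorphic anomaly equation.

\section{Sketch of the method}\label{sketch}\noindent
We follow the program of \cite{greer}. A rational curve in $X$ over a map $C\to B$ is a section of $X_C=X\times_BC$, and sections are Hodge classes in a Hodge structure of weight two. The theorem of Kudla-Millson \cite{km} gives modularity over the locus where $X_C$ is smooth. The difficulty is the boundary, because $h^{2,0}$ grows with $\beta$ and the degenerations involve many parameters. Rather than complete the period space, we take closures in the total space of the bundle $H^{0,2}$.

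Here is the general setting. Let $S$ be a smooth connected quasi-projective variety, and let $H_\Z$ be a polarized variation of Hodge structure of weight two on a dense Zariski open set $S^\circ$. Set $H=H_\Z\otimes\R$ and $Q(v)=(v,v)/2$, with the sign chosen so that $Q$ is positive on real $(1,1)$-classes. Fix a monodromy invariant coset $P\subset H_\Q$ of $H_\Z$, and a vector bundle $F$ of rank $p$ on $S$ which extends $H^{0,2}$. A flat local section $v$ of $H$ gives a holomorphic section $s(v)=v^{0,2}$ of $F$.\\\\
{\bf Assumption A.} {\it The Hodge metric on $F$ is locally bounded on $S$. For each $m$, the sum of the graphs of the $s(v)$, over $v\in P$ with $Q(v)=m$, is a cycle whose closure $\mathcal Z_m$ in the total space of $F$ is an analytic cycle.}

\begin{defn}
The completed Noether-Lefschetz class $\NL_m\in H^{2p}(S,\Q)$ is the pullback of $[\mathcal Z_m]$ by the zero section.
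\end{defn}\noindent
Fix a Whitney stratification of $S$ with connected strata and open stratum $S^\circ$. Write $\sigma<\rho$ if $\sigma$ lies in the boundary of $\rho$. Let $\Pi_\sigma$ be the local monodromy group at a point of $\sigma$, acting on a nearby fiber $H$. For a subspace $K\subset H$, let $\nu(K)$ be the largest dimension of a subspace of $K$ on which $Q\leq0$.\\\\
{\bf Assumption B.} {\it For each $\sigma$ there are rational $\Pi_\sigma$-stable subspaces $\Lambda_\sigma,K_\sigma\subset H$, locally constant along $\sigma$, and equal to $H$ and $0$ on the open stratum. With $W_\sigma=\Lambda_\sigma\cap\Lambda_\sigma^\perp$, they satisfy the following conditions.
\begin{enumerate}
\item $\Pi_\sigma$ fixes each $\lambda\in\Lambda_\sigma$, and $s(\lambda)$ extends holomorphically near $\sigma$.
\item $\Lambda_\sigma^\perp=K_\sigma+W_\sigma$, and $\Pi_\sigma$ acts trivially on $W_\sigma^\perp/K_\sigma$.
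\item If $\sigma<\rho$, then $\Lambda_\sigma\subset\Lambda_\rho$ and $K_\rho\subset K_\sigma$. For each local chain $\sigma_1<\dots<\sigma_l<\rho$, the space $W_\rho$ has a rational basis which is contained in $K_{\sigma_i}\cup W_{\sigma_i}$ for every $i$.
\item $\nu(K_\sigma)\leq2\codim\sigma-2$ for every $\sigma\neq S^\circ$.
\end{enumerate}}
\medskip\noindent
Let $\Gamma_P\subset\Mp_2(\Z)$ be the stabilizer of the characteristic function of $P$ in the Weil representation.

\begin{thm}\label{quasimod}
Under Assumptions A and B,
$$\sum_m\NL_m\,q^m\in H^{2p}(S,\Q)\otimes\QMod_{\rk H/2}(\Gamma_P).$$
\end{thm}\noindent
Along a Type II boundary divisor one takes $K=0$. Along a Type III divisor, (4) fails, and for $p=1$ the series is then only mixed mock modular \cite{egt,garcia}. For other boundary results, see \cite{bz,fm,ggi} and the survey \cite{gt}. The point of (4) is that in our families Type III behavior first occurs in codimension two. The inequality plays the role of $\delta$-regularity in Ng\^o's support theorem \cite{ngo}.

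Section \ref{reduction} replaces $\ov M_0(B,\beta)$ by a smooth variety $S$. Section \ref{hodge} checks Assumption B, and Section \ref{compact} checks Assumption A and identifies the potential. Section \ref{series} proves Theorem \ref{quasimod}, and can be read on its own.

\section{Reductions}\label{reduction}\noindent
In the abelian case, put $\fB=\PP^1$ and $\mathcal U=X$. In the genus one case, let $\fB$ be the stack of genus one curves which are smooth or of type $I_r$ or $II$, with an ample line bundle of degree $N$, and let $\mathcal U$ be the universal curve. These curves are reduced and planar, so $\fB$ and $\mathcal U$ are smooth. In both cases $X=B\times_\fB\mathcal U$. We also write $\Delta$ for the discriminant in $\fB$.

A vector bundle $\g$ of rank $n$ on $\fB$ acts on $\mathcal U$ by fiberwise translations. In the abelian case it is the Lie algebra of the N\'eron model. In the genus one case it is $L^{-1}$, acting through the vector fields dual to $\Omega_{\mathcal U/\fB}\to\omega_{\mathcal U/\fB}$. For a map $C\to\fB$, let $\T$ be the pullback of the tangent complex of $\fB$.

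\begin{lemma}\label{smooth}
In the stack of genus 0 prestable maps $C\to\fB$, the image of $\ov M_0(B,\beta)$ has an open neighborhood $\fS$ of finite type on which:
\begin{itemize}
\item $\HH^1(C,\T\otimes I_z)=0$ for all $z\in C$, and $H^0(C,\g)=0$;
\item in the genus one case, $L$ is nef on $C$, and a component of positive degree contained in $\Delta$ has only integral fibers.
\end{itemize}
\end{lemma}
\begin{proof}
In the abelian case take $\fS=\ov M_0(\PP^1,d)$. The hypothesis on vector fields says that $\g$ is a sum of negative line bundles, so the statement is clear.

In the genus one case, the first condition is open. Since $C$ is a tree, it suffices to check that $\HH^1(C_i,\T(-1))=0$ for each component $C_i$ of a stable map to $B$. This is clear if $C_i$ is contracted. Over the locus of integral fibers, $\fB$ is a gerbe over the Weierstrass stack $[\mathbb A^2/\mathbb G_m]$. So if all fibers over $C_i$ are integral, $\mathcal H^0(\T)$ is a quotient of the nef bundle $L^4\oplus L^6$. Otherwise $C_i$ is not contained in $\Delta$, and the $j$-invariant is nonconstant on it. Then $\mathcal H^0(\T)$ has rank one and receives a generically nonzero map from $T_{C_i}$. The vanishing follows in each case.

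Nefness is open. Finally, remove the closure of the locus where a component of positive degree in $\Delta$ has a reducible fiber. A point of this closure has a connected subcurve of positive degree, contained in $\Delta$, with a reducible fiber. By hypothesis it does not come from a map to $B$.
\end{proof}\noindent
It follows that $\fS$ is smooth, and that the locus with a given dual graph and $l$ nodes is smooth of codimension $l$. Evaluation at any point of $C$ is a smooth map to $\fB$, even with $C$ fixed. In particular, if $\CC$ is the universal curve, then $\X=\CC\times_\fB\mathcal U$ is smooth. The spaces
$$F_t=H^1(C_t,\g)$$
form a vector bundle $F$ on $\fS$. Let $p$ be its rank.

Consider the genus 0 stable maps to $\X$ of $\LL$-degree $m$ whose image cycle in $\CC$ is a fiber $[C_t]$. Their virtual class pushes forward to a class $G_m\in H^{2p}(\fS,\Q)$.

\begin{prop}\label{pullback}
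$F_\beta(q)=\sum_m q^m\, G_m\cap\left[\ov M_0(B,\beta)\right]^{vir}$.
\end{prop}
\begin{proof}
A stable map $\Sigma\to X$ is the same as a stable map $C\to B$, together with a stable map $\Sigma\to X_C$ of degree one over $C$. So the space of stable maps to $X$ is a base change of the space defining $G_m$. The contraction $\epsilon:\Sigma\to C$ has $R\epsilon_*\OO_\Sigma=\OO_C$, and $T_{X/\mathcal U}$ is the pullback of $T_{B/\fB}$. Hence the obstruction theories are compatible. Since $\fS$ is smooth, the formula follows from the functoriality of virtual pullback and its compatibility with proper pushforward \cite{manolache}.
\end{proof}\noindent
After adding an ample line bundle on $C$ to the data, $\fS$ is the quotient of a quasi-projective variety by a linear group. It then has a smooth morphism from a smooth quasi-projective variety $S$ which is an isomorphism on $H^{2p}$ \cite{eg}. We replace $\fS$ by a connected component of $S$.

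Call $t\in S$ {\it ordinary} if the nodes of $C_t$ lie outside $\Delta$, and $C_t$ meets $\Delta$ transversely. By generic smoothness, the general point of each locus with fixed dual graph is ordinary. Let $S^\circ$ be the set of ordinary points with $C_t$ smooth. We define an integer $\delta(t)$, equal to $0$ at ordinary points, as follows at the other points.
\begin{itemize}
\item In the abelian case, let $D$ run over the connected components of the preimage of $\Delta$ in $C_t$. Let $b_D$ be the number of non-contracted branches meeting $D$. Put $\delta(t)=\sum_D(b_D-1)$.
\item In the genus one case, let $k_i=\deg L|_{C_i}$. Let $k_i'$ be the degree of the fundamental line bundle of the minimal Weierstrass model over $C_i$, with $k_i'=0$ if $C_i\subset\Delta$. Put $\delta(t)=l+\sum_i(k_i-k_i')$, where $l$ is the number of nodes.
\end{itemize}
Choose a Whitney stratification along which these data, and the topology of $C_t$ with the preimage of $\Delta$, are locally constant.

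\begin{lemma}\label{delta}
On every stratum $\sigma\neq S^\circ$, we have $\delta<\codim\sigma$.
\end{lemma}
\begin{proof}
We may assume that $\sigma$ is not ordinary, so that $\codim\sigma\geq l+1$. In the abelian case $\delta\leq l$, and we are done.

In the genus one case, put $d_i=k_i-k_i'$. We may assume that some $d_i$ is positive. We claim that the tangent space to $\sigma$ imposes at least $3d_i$ conditions on $\HH^0(C_i,\T)$, and at least $3d_i-2$ conditions on the deformations which vanish at any one given point.

If $C_i\subset\Delta$ has positive degree, its fibers are integral. The Weierstrass data $(a_4,b_6)$ with vanishing discriminant have codimension $8k_i+1$, and fixing their value at a point costs at most two conditions. This proves the claim for $C_i$.

Otherwise $d_i$ is a sum of local orders of non-minimality. At a point of order $o\geq1$, with local coordinate $z$, consider the first order deformations
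$$z^{-j}(4a_4,6b_6),\qquad 1\leq j\leq\min(\ord a_4,\ord b_6).$$
They are trivial away from the point, so they extend over $C_i$. Their images span a subspace of $\OO/z^{4o}\oplus\OO/z^{6o}$ of dimension
$$\min(\ord a_4,\ord b_6)-\min(\ord a_4-4o,\ \ord b_6-6o)\geq4o.$$
The tangent space to $\sigma$ maps into the line given by moving the point. This gives $4o-1\geq 3o$ conditions, independently at each such point. Vanishing at a given point removes at most two of them.

Root the tree at a component with $d_i>0$. Filter $\HH^0(C,\T)$ by vanishing on successive components, going outward. By Lemma \ref{smooth}, the graded pieces are the deformations of the root, and those of the other components which vanish at their inner nodes. Since $3d_i-2\geq d_i$ when $d_i>0$, we get $\codim\sigma\geq l+2+\sum d_i$.
\end{proof}

\section{Hodge Theory}\label{hodge}\noindent
Let $C=C_t$ with $t\in S^\circ$, and let $V\subset\g|_C$ be the sheaf of periods. It is the direct image of a local system of rank $2n$ on $C\smallsetminus\Delta$. Each local monodromy $T$ is a transvection, and $T-1$ has torsion free cokernel. The smooth locus $X_C^{sm}$ of $X_C\to C$ is a torsor under the N\'eron model $\mathcal A=\g/V$. Put
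$$H_\Z=H^1(C,V)/\text{torsion},$$
with the form given by cup product and the polarization. By Zucker \cite{zucker}, this is a polarized variation of Hodge structure of weight two on $S^\circ$. It has $H^{0,2}=H^1(C,\g)=F_t$, and $s$ is induced by $V\subset\g$. Since $H^0(C,V)=0$, an Euler characteristic count gives
$$\rk H=\#(C\cap\Delta)-4n=2w.$$
The $L^2$ metric on $F^\vee=H^0(\omega_C\otimes\g^\vee)$ is locally bounded below on $S$, by Fatou's lemma. So the Hodge metric on $F$ is locally bounded.

A class $\xi\in F_t$ is a $\g$-torsor on $C$, and twisting by it gives a fibration $X_C^\xi\to C$. A smooth trivialization of the torsor gives a diffeomorphism $X_C^\xi\simeq X_C$, unique up to isotopy. Thus curves in $X_C^\xi$ have an $\LL$-degree. Let $\widetilde P$ be the set of pairs consisting of a class $\xi$ and a section of $X_C^\xi$. By the sequence
\begin{equation}\label{exp}
0\to V\to\g\to\mathcal A\to0,
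\end{equation}
it is either empty or a torsor under $H^1(C,V)$. If it is empty, Lemma \ref{dimension} below shows that all $G_m$ vanish. We assume that it is not.

\begin{prop}\label{coset}
The quotient of $\widetilde P$ by torsion is canonically a coset $P\subset H_\Q$ of $H_\Z$. The pair corresponding to $v\in P$ has $\xi=s(v)$ and degree $Q(v)+c$, where $c\in\Q$ depends only on $\beta$.
\end{prop}
\begin{proof}
In a smooth fiber, the points $x_0$ about which $\LL$ is symmetric differ by $2N$-torsion. So $x\mapsto2N(x-x_0)$ is well defined. By the N\'eron property it extends to a map $\phi:X_C^{sm}\to\mathcal A$, equivariant for multiplication by $2N$. Pairs for the trivial torsor $\mathcal A$ are the elements of $H^1(C,V)$, with $\xi=s(v)$ once signs are fixed. Applying $\phi$ and dividing by $2N$ gives the map $\widetilde P\to H_\Q$.

Let $\Theta$ be the symmetric $\Q$-line bundle on $\mathcal A$ which represents the polarization and is trivial along the zero section. A class $v\in H^1(C,V)$ is represented by a smooth section of $\mathcal A$ which vanishes near $\Delta$. Its $\Theta$-degree is the integral of the flat polarization form, which is $Q(v)$, as in \cite{cz}. The fibers are irreducible, so $\LL-(2N)^{-2}\phi^*\Theta$ is pulled back from the base. This construction works over $\fB$ outside codimension two. Hence the difference is a $\Q$-line bundle on $\fB$, and $c$ is its degree on $\beta$.
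\end{proof}

\begin{lemma}\label{level}
Let $V^\vee\supset V$ be the direct image of the dual lattice under the polarization. Then $H_\Z^\vee=H^1(C,V^\vee)/\text{torsion}$, and $\Gamma_P$ contains the standard lift of $\Gamma(8N)$.
\end{lemma}
\begin{proof}
The lattice $H_\Z$ is the image of $H^1_c(C\smallsetminus\Delta,V)$. By Poincar\'e duality, its dual consists of the classes in $H^1(C\smallsetminus\Delta,V^\vee)$ which are torsion near each puncture. The local cohomology groups there are torsion free, which gives the first statement. It follows that $NH_\Z^\vee\subset H_\Z$.

Degrees are integers, so $(v,h)+Q(h)\in\Z$ for $v\in P$ and $h\in H_\Z$. Thus $P\subset\frac12H_\Z^\vee$ is a union of cosets of the even lattice $2H_\Z$ in its dual. The level of this lattice divides $8N$, so its Weil representation is trivial on the standard lift of $\Gamma(8N)$ \cite{borch}.
\end{proof}

\begin{prop}\label{assB}
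Assumption B holds.
\end{prop}
\begin{proof}
Let $t\in\sigma$, and let $C_t^\circ$ be the complement in $C_t$ of the nodes and the preimage of $\Delta$. Define $\Lambda_\sigma$ to be the image of $H^1_c(C_t^\circ,V_\R)$ in a nearby fiber $H$. Its elements are represented by cocycles on the family $\CC$ near $t$. This gives (1), and the inclusions $\Lambda_\sigma\subset\Lambda_\rho$. By Lemma \ref{delta}, condition (4) will follow from $\nu(K_\sigma)\leq2\delta$.

{\it Genus one case.} If $\sigma$ is ordinary, $\Lambda_\sigma^\perp$ is spanned by classes supported on the disjoint vanishing loops of the nodes. It is isotropic, and we take $K_\sigma=0$. Otherwise take $K_\sigma=\Lambda_\sigma^\perp$. Conditions (2) and (3) are immediate, since the ordinary locus is open. In the second case, $\Lambda_\sigma/W_\sigma$ is the sum of the parabolic cohomology groups of the components not contained in $\Delta$. Its negative index is $2\sum p_i$, where $p_i=\max(k_i'-1,0)$. Since $p=k-1$,
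\begin{equation}\label{pg}
\tfrac12\nu(K_\sigma)=p-\sum p_i\leq\delta.
\end{equation}

{\it Abelian case.} Over a disk around each point of $\Delta$, fix an orthogonal splitting $V_\Q=V'\oplus V''$. Here $V'$ has rank two and carries the transvection, and $V''$ is trivial. On a nearby smooth curve $C$, consider the following disjoint pieces:
\begin{itemize}
\item an annulus for each node of $C_t$ outside $\Delta$;
\item for each $D$, the corresponding component $C_D$ of the preimage of a small disk. It is a planar surface with $b_D$ boundary circles.
\end{itemize}
The local monodromy is supported on these pieces, and it respects the splitting on each $C_D$. The space $\Lambda_\sigma^\perp$ is the image of their compactly supported cohomology. Hence $\Lambda_\sigma^\perp=K_\sigma+I_\sigma$, where we let $K_\sigma$ be the image of $\bigoplus H^1_c(C_D,V'_\R)$, and $I_\sigma$ comes from the annuli and from $V''$.

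The space $I_\sigma$ is spanned by boundary loops tensored with flat vectors, so $I_\sigma\subset W_\sigma$. A class orthogonal to $I_\sigma$ vanishes on the annuli, and has zero $V''$-component on each $C_D$. Its variation under monodromy therefore lies in $K_\sigma$. This proves (2).

If $\sigma<\rho$, the pieces of $\rho$ lie inside those of $\sigma$, so $K_\rho\subset K_\sigma$. The space $W_\rho$ is spanned by $K_\rho\cap W_\rho$ and by loops tensored with flat vectors. For loops lying over one of the fixed disks, choose these vectors in $V'$ or in $V''$. Each resulting class lies in $K_\sigma$ or in $I_\sigma$, for all $\sigma$ in a chain at once. This proves (3).

Finally, suppose that $C_D$ contains $a$ points over $\Delta$. An Euler characteristic count gives
$$\dim H^1_c(C_D,V')=2(b_D-1)+(a-1).$$
A disk in $C_D$ containing the $a$ points carries the monodromy of a deformed $I_a$ fiber. It contributes a positive definite subspace, spanned by the root lattice $A_{a-1}$. Hence $\nu(K_\sigma)\leq2\sum(b_D-1)=2\delta$.
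\end{proof}

\section{Compactifying the Noether-Lefschetz Loci}\label{compact}\noindent
The twists $X_C^\xi$ now play the role of the twistor family in \cite{bl}. Since $H^0(C_t,\g)=0$ for all $t$, there is a tautological $\g$-torsor on $\CC\times_SF$. Twisting by it gives a complex manifold
$$\X^F\to\CC\times_SF\to F,$$
whose restriction to the zero section is $\X$. Let $\mathcal M_m$ be the space of genus 0 stable maps to the fibers of $\X^F\to F$, of $\LL$-degree $m$ and of degree one over $C_t$.

The map $\mathcal M_m\to F$ is proper. Indeed, in a smooth trivialization of the torsor, the twisted complex structure differs from the original one by a tensor which is vertical-valued and factors through the tangent bundle of $\CC\times_SF$. Over a compact subset of $F$, it is tamed by a K\"ahler form on $\X$ plus a large multiple of one on $\CC\times_SF$. So Gromov compactness applies.

The construction of \cite{bf}, applied to analytic spaces as in \cite{pardon}, gives $\mathcal M_m$ a virtual class in Borel-Moore homology. Its complex dimension is $\dim F+\chi(\g)=\dim S$. Let $\mathcal G_m$ be its pushforward to $F$. By deformation invariance, $G_m$ is the pullback of $\mathcal G_m$ by the zero section.

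\begin{lemma}\label{dimension}
The image of $\mathcal M_m$ meets $F_t$ in dimension at most $\delta(t)$. Consequently $\mathcal G_m$ is an analytic cycle, and it is the closure of its restriction over $S^\circ$.
\end{lemma}
\begin{proof}
A stable map gives a section over each component $C_i$. Suppose that $C_i\not\subset\Delta$, and pass to the relatively minimal resolution over $C_i$. There are finitely many choices of fiber components for the section to meet. For each choice, (\ref{exp}) shows that the pairs consisting of a twist and a section form a countable set.

At a non-ordinary point in the genus one case, this confines the image of $\xi$ under the surjection $F_t\to\bigoplus H^1(C_i,\OO(-k_i'))$ to a countable set. The bound follows from (\ref{pg}).

In all other cases, fix the twists and sections on the components where $\g$ is nontrivial. Then $\xi$ is determined by an element of $\g^b/\g$ for each node, or tree of remaining components, which joins $b$ of them. After translation by this element, the $b$ sections must meet a connected rational curve in the fiber. In a smooth fiber they must coincide, which leaves countably many choices. In a scroll, a connected rational curve lifts to a slice $Y\times\{pt\}$. This leaves countably many translates of a subspace of dimension $b-1$, and the bound follows.

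By Lemma \ref{delta}, the part of the image over $S\smallsetminus S^\circ$ has dimension less than $\dim S$. This gives the second statement.
\end{proof}

\begin{thm}\label{gwnl}
Assumption A holds, and
$$\sum_mG_m\,q^m=\left|H^1(C,V)_{tors}\right|\cdot\frac{q^c}{\mathsf E(q)}\cdot\sum_m\NL_m\,q^m.$$
\end{thm}
\begin{proof}
Over $S^\circ$, a stable map $f:\Sigma\to X_C^\xi$ consists of a section $v\in\widetilde P$ and trees attached in the singular fibers. Bounds on $Q(v)$ and $s(v)$ bound the Hodge norm of $v$, so locally only finitely many $v$ occur. Each defines an open and closed part of $\mathcal M_m$, lying over the graph of $s(v)$. We compute its multiplicity.

Away from $\Delta$, the section trivializes any infinitesimal change of the twisting torsor. So an infinitesimal deformation of $(\xi,f)$ is a collection of deformations of the germs of $f$ along its trees, each taken modulo translation by germs of sections of $\g$. The obstruction theory localizes in the same way. If $\mathcal N$ is the normal complex of $f$ and $\epsilon:\Sigma\to C$ is the contraction, then $F_t=R\Gamma(C,\g)[1]$, so the tangent complex of $\mathcal M_m$ over $S$ is
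$$R\Gamma\left(\Sigma,\mathrm{Cone}(\epsilon^*\g\to\mathcal N)\right).$$
The cone is supported on the trees.

Each tree lifts to $Y\times\C^{n-1}$, and the translations absorb the factor $\C^{n-1}$. Locally on $S^\circ$, the moduli space with its obstruction theory is therefore the product of $S^\circ$ with one factor for each singular fiber, and these factors depend only on $Y$. So the generating series of multiplicities is a product of factors $\mathsf b(q^e)$, one for each singular fiber of $X_C$. Here $e$ is the degree of a ruling, and $\mathsf b$ is a universal series with constant term 1.

For a rational elliptic surface $F=0$, and Bryan-Leung \cite{bl} computed the series of a section plus fibers to be $\prod(1-q^j)^{-12}$. Hence $\mathsf b(q)=\prod(1-q^j)^{-1}$. Over $S^\circ$ we obtain
$$\sum_m\mathcal G_m\,q^m=\frac1{\mathsf E(q)}\sum_{v\in\widetilde P}\left[\text{graph of }s(v)\right]q^{Q(v)+c}.$$
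All multiplicities are nonnegative, so the graphs with $Q(v)+c=m$ are among the components of the analytic cycle $\mathcal G_m$. This gives Assumption A. By Lemma \ref{dimension}, the identity extends to closures. We conclude by restricting to the zero section.
\end{proof}

\section{Completed Noether-Lefschetz Series}\label{series}\noindent
We now prove Theorem \ref{quasimod}. Let $\zeta$ be a Thom form of $F$ with fiberwise compact support, and write $q=e^{2\pi i\tau}$ with $\tau=x+iy$. Over $S^\circ$, the series is obtained by summing $q^Qs^*\zeta$ over $P$, as in \cite{garciasuper,branch}. We keep $q^Qs^*\zeta$ as a form on the whole real vector bundle $H$, where it is closed for Witten's deformed differential \cite{witten}. By (4), its class extends uniquely over the boundary. We will construct the extension in one way from the cycles $\mathcal Z_m$, and in another way from theta functions.

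Put $E_\sigma=K_\sigma\cap W_\sigma$, which is the radical of $K_\sigma$, and put $\ov\Lambda_\sigma=\Lambda_\sigma/W_\sigma$. The negative index of $H$ is $2p$, so (2) gives
\begin{equation}\label{index}
\nu(\ov\Lambda_\sigma)+\dim(W_\sigma/E_\sigma)=2p-\nu(K_\sigma).
\end{equation}
{\bf Step 1. A vanishing lemma.} Triangulate $S$ compatibly with the strata. On the barycentric subdivision, let $\ell_\sigma$ be the sum of the barycentric coordinates of the vertices in $\sigma$. The data of Assumption B extend over the star $\{\ell_\sigma>0\}$. For small $\varepsilon$, the sets $U_\sigma=\{\ell_\sigma>\varepsilon\}$ cover $S$. They meet only along chains of strata, and each intersection is homotopy equivalent to the corresponding intersection of stars. Adjoin a formal smallest stratum $\emptyset$, with $U_\emptyset=S$, $\Lambda_\emptyset=0$ and $K_\emptyset=H$.

By a {\it system} we mean flat bundles $D_\sigma$ of bounded complexes of Fr\'echet spaces on the $U_\sigma$, with $D_\emptyset=\C$, together with chain maps of de Rham complexes
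$$T_{\sigma\rho}:\Omega(D_\rho)\to\Omega(D_\sigma)\quad\text{on }U_\sigma\cap U_\rho,\qquad\sigma<\rho.$$
We require these to be linear over forms on $S$, and to satisfy $T_{\sigma\rho}T_{\rho\mu}=T_{\sigma\mu}$. A system has a \v Cech complex
$$\mathsf C=\bigoplus_{\emptyset<\sigma_0<\dots<\sigma_l}\Omega\left(U_{\sigma_0}\cap\dots\cap U_{\sigma_l},D_{\sigma_0}\right).$$
The maps $T_{\emptyset\sigma}$ induce $\ev:H^*(\mathsf C)\to H^*(S,\C)$. Let $\mathsf C'$ be the kernel of the projection of $\mathsf C$ to the summand of the open stratum.

\begin{lemma}\label{vanish}
Suppose that each $D_\sigma$ is fiberwise homotopy equivalent, by continuous maps, to a complex with zero differential in degrees $\geq2p-\nu(K_\sigma)$. Then $H^j(\mathsf C')=0$ for $j\leq2p+1$. In particular, a class of degree $2p$ on the open stratum extends uniquely to $H^{2p}(\mathsf C)$.
\end{lemma}
\begin{proof}
Filter $\mathsf C'$ by $\sigma_0$. The graded piece for $\sigma$ computes the cohomology of the star of $\sigma$, with supports in $\sigma$ and coefficients in $D_\sigma$. By the Thom isomorphism, it vanishes below degree $2\codim\sigma+2p-\nu(K_\sigma)$. This is at least $2p+2$, by (4).
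\end{proof}\noindent
The proof uses only partitions of unity, the Poincar\'e lemma and the fiberwise homotopies. It therefore applies to currents on $S$ as well as to smooth forms. It also applies to families of cochains with any smoothness, growth or equivariance condition which is preserved by the homotopies and by the $T_{\sigma\rho}$.\\\\
{\bf Step 2. The holomorphic system.} Let $\widetilde\Pi_\sigma$ be the group of affine maps generated by $\Pi_\sigma$ and the translations by $K_\sigma\cap H_\Z$. Regard $P+\Lambda_\sigma$ as a disjoint union of cosets of $\Lambda_\sigma$, and put
$$\M_\sigma=(P+\Lambda_\sigma)/\widetilde\Pi_\sigma,$$
with $\M_\emptyset$ a point. These manifolds form a flat bundle over $U_\sigma$.

The group moves points by vectors of $\Lambda_\sigma^\perp$. So the form $dQ$ and the functions $(\lambda,v)$, for $\lambda\in\Lambda_\sigma$, descend to $\M_\sigma$. Each component is the quotient of a coset by translations along $W_\sigma$. By (2), finitely many components lie in $W_\sigma^\perp$, and they have the form
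\begin{equation}\label{components}
(a+\Lambda_\sigma)/(E_\sigma\cap H_\Z),\qquad a\in K_\sigma\text{ rational}.
\end{equation}
Let $D_\sigma$ be the complex of Schwartz forms on $\M_\sigma$, with differential
$$d_\tau=d-2\pi i\tau\,dQ\wedge.$$
Let $T_{\sigma\rho}$ be restriction to $(P+\Lambda_\sigma)/\widetilde\Pi_\rho$, followed by the sum over the sheets of its covering map to $\M_\sigma$. This defines a system.

The hypothesis of Lemma \ref{vanish} holds. For $\lambda\in\Lambda_\sigma$ we have
$$d_\tau\iota_\lambda+\iota_\lambda d_\tau=\nabla_\lambda:=\partial_\lambda-2\pi i\tau(\lambda,v).$$
On a component outside $W_\sigma^\perp$, some member $\lambda$ of a fixed rational basis of $W_\sigma$ has $(\lambda,v)$ constant and bounded away from zero. Then $\nabla_\lambda$ is inverted by convolution with a decaying exponential. So these components contribute a contractible complex.

On a component (\ref{components}), multiply by $e^{-2\pi ixQ}$ and rescale. The complex becomes a tensor product of two-term complexes. They are $\partial+2\pi v$ for a positive direction, $\partial-2\pi v$ for a negative direction, $\partial$ on a line for a direction of $W_\sigma/E_\sigma$, and $\partial$ on a circle for a direction of $E_\sigma$. All four split continuously, and the second and third have cohomology only in degree one. By (\ref{index}), this is the required bound. The homotopies depend smoothly on $\tau$, and grow at most polynomially as $y\to\infty$.

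On the open stratum $\M=H$. On the support of $s^*\zeta$, the function $Q$ grows like $|v|^2$. Hence
$$\psi^\circ=q^Q\,s^*\zeta$$
is a $d_\tau$-closed Schwartz form of degree $2p$. Extend it to a cocycle $\psi$, and put
$$Z(\tau)=\ev[\psi]\in H^{2p}(S,\C).$$
We may choose $\psi$ smoothly in $\tau$. Then $\partial_{\bar\tau}\psi$ is a cocycle of degree $2p$ in $\mathsf C'$, hence exact. So $Z$ is holomorphic.\\\\
{\bf Step 3. The expansion of $Z$.} We show that
\begin{equation}\label{asymp}
Z(iy)\sim\sum_m\NL_m\,e^{-2\pi my}\qquad(y\to\infty).
\end{equation}
Work with currents on $S$. For $v\in P$, let $\mathcal Z_v$ be the part of $\mathcal Z_{Q(v)}$ near $\sigma$ which comes from the orbit $\Pi_\sigma v$. Let $\xi$ be the fiber coordinate of $F$, and let $\mathrm{pr}:F\to S$ be the projection. By (1), the formula
$$u_\sigma(v+\lambda)=\mathrm{pr}_*\left([\mathcal Z_v]\wedge\zeta(\xi+s(\lambda))\right),\qquad\lambda\in\Lambda_\sigma,$$
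defines a closed form on the bundle $(P+\Lambda_\sigma)/\Pi_\sigma$, smooth in $\lambda$ and locally integrable on $U_\sigma$. Over $S^\circ$ it is the sum of $s^*\zeta$ over $\Pi_\sigma$-orbits. So the $u_\sigma$ are strictly compatible with restriction and summation.

For any $m_0$, the part of the support of $u_\sigma$ with $Q\leq m_0+1$ is proper over $U_\sigma$. To see this, recall that the Hodge norm of a real vector is
$$\|v\|^2=2Q(v)+4|s(v)|^2.$$
By Assumption A and (1), it is locally bounded on that part of the support, and also on bounded subsets of $\Lambda_\sigma$. Write a point of the support over $S^\circ$ as $v+\lambda$, with $v\in P$ and $\lambda$ bounded. Then $s(v)$ and $\|v\|$ are bounded, so $Q(v)$ takes finitely many values. Each $\mathcal Z_m$ is locally finite, so $v$ lies in finitely many $\Pi_\sigma$-orbits, as required.

Let $\chi$ be a cutoff function equal to $1$ below $m_0$ and to $0$ above $m_0+1$. The forms $\chi(Q)q^Qu_\sigma$ push forward to the $\M_\sigma$, and give a cochain $\psi_1$ with no \v Cech differential. Its evaluation is a closed current in the class $\sum\chi(m)\NL_m\,q^m$.

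Call a family of cochains negligible if it is $O(e^{-2\pi m'y})$ in every seminorm, for every $m'<m_0$. The differential of $\psi_1$ is supported where $Q\geq m_0$, so it is negligible. So is the cochain $\psi_2=(1-\chi(Q))\psi^\circ$ on the open stratum. The total differential of $\psi_1+\psi_2$ is a negligible cocycle of degree $2p+1$ in $\mathsf C'$. By Lemma \ref{vanish}, it is the differential of a negligible $\psi_3\in\mathsf C'$. We may take $\psi=\psi_1+\psi_2-\psi_3$, which proves (\ref{asymp}).\\\\
{\bf Step 4. Averaging near the boundary.} We deform the system so that, on $U_\sigma$, sums along $W_\sigma$ become integrals.

By (3), there is a locally finite family of bump functions $f_j:S\to[0,1]$ and rational flat vectors $w_j\in W_{\rho(j)}$, with $w_j$ defined near the support of $f_j$, such that:
\begin{itemize}
\item at every point of $U_\rho$, the $w_j$ with $\rho(j)=\rho$ and $f_j=1$ nearby span $W_\rho$;
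\item if $U_\sigma$ meets the support of $f_j$ and $\sigma<\rho(j)$, then $w_j\in K_\sigma\cup W_\sigma$.
\end{itemize}
We take the support of $f_j$ inside the star of $\rho(j)$. For $\sigma<\rho$ we have $W_\sigma\subset\Lambda_\rho$, which is orthogonal to $W_\rho$. So the $w_j$ present at any one point span an isotropic subspace.

Put $r_j=f_j/(1-f_j)$ and $\ov\nabla_\lambda=\partial_\lambda-2\pi i\bar\tau(\lambda,v)$. Define commuting heat operators
$$\mathsf H_j=\exp\left(\frac{r_j}y\nabla_{w_j}\ov\nabla_{w_j}\right)\left(1+\frac{dr_j}y\wedge\ov\nabla_{w_j}\iota_{w_j}\right).$$
We have $[d_\tau,\nabla_\lambda]=0$ and $[d_\tau,\ov\nabla_\lambda]=-4\pi y\,(\lambda,dv)\wedge$. It follows that $\mathsf H_j$ commutes with the total differential modulo the ideal generated by $(w_j,dv)$. Set
\begin{equation}\label{heat}
T'_{\sigma\rho}=T_{\sigma\rho}\circ\prod_{w_j\in\Lambda_\rho\smallsetminus\Lambda_\sigma}\mathsf H_j.
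\end{equation}
The vectors in this product lie in $K_\sigma$, so $(w_j,dv)$ vanishes on the cosets of $\Lambda_\sigma$. Hence $T'_{\sigma\rho}$ is a chain map. In a composition of transition maps, each $\mathsf H_j$ is applied once, at the step where $w_j$ leaves $\Lambda$. Hence $T'_{\sigma\rho}T'_{\rho\mu}=T'_{\sigma\mu}$.

We must check that (\ref{heat}) makes sense where $f_j=1$. The map $T_{\sigma\rho}$ sums over translates by a multiple of $w_j$. By Poisson summation, it is a rapidly convergent sum of terms on which $\partial_{w_j}$ and $(w_j,v)$ act by scalars $2\pi ia$ and $b$, with $(a,b)$ in a lattice. On such a term, the exponential in $\mathsf H_j$ equals
$$\exp\left(-4\pi^2r_j\,|a-\tau b|^2/y\right).$$
So (\ref{heat}) extends smoothly to $f_j=1$, where only the term $a=b=0$ survives. That term restricts to $w_j^\perp$ and integrates along $w_j$.

Replacing $f_j$ by $zf_j$, for $z\in[0,1]$, gives a system on $S\times[0,1]$ to which Lemma \ref{vanish} applies. Therefore the system $T'$ computes the same class $Z(\tau)$.\\\\
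{\bf Step 5. The automorphic system.} Let $G=\Mp_2(\R)$, and let $g_\tau$ be the standard upper triangular element with $g_\tau i=\tau$. For a nondegenerate rational quadratic space $\mathsf V$, let $\mathcal S_f(\mathsf V)$ be the span of the characteristic functions of cosets of lattices. We use the following standard properties of the Weil representation \cite{lv}.
\begin{itemize}
\item $G$ acts on Schwartz functions on $\mathsf V_\R$, with moderate growth, and
$$\omega(g_\tau)f(v)=y^{\dim\mathsf V/4}e^{2\pi ixQ(v)}f(\sqrt y\,v).$$
It acts linearly on the span of $\partial_\lambda$ and $(\lambda,v)$, for each $\lambda$.
\item $\Mp_2(\Z)$ acts on $\mathcal S_f(\mathsf V)$, and $\theta(g;\phi,f)=\sum_v\phi(v)\,\omega(g)f(v)$ satisfies $\theta(\gamma g;\gamma\phi,f)=\theta(g;\phi,f)$.
\item Orthogonal sums correspond to tensor products.
\item For $J\subset\mathsf V$ isotropic, reduction to $J^\perp/J$ intertwines both actions. It sends $f$ to its integral along $J$, and $\phi$ to its density along $J$.
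\end{itemize}
Let $A_\sigma$ be the complex
$$\mathcal S_f(\ov\Lambda_\sigma)\otimes\left\{E_\sigma\text{-invariant forms on }\Lambda_\sigma,\text{ Schwartz on }\Lambda_\sigma/E_\sigma\right\},$$
with the fixed differential $d_i=d+2\pi\,dQ\wedge$. Only a finite dimensional part of the first factor will be needed. As in Step 2, $A_\sigma$ satisfies the hypothesis of Lemma \ref{vanish}.

For each $g\in G$ we define transition maps. For $\sigma<\rho$, put
$$K'=K_\sigma\cap\Lambda_\rho,\qquad R=K_\sigma\cap(W_\rho+W_\sigma),\qquad\mathsf V_{\sigma\rho}=K'/R.$$
By (2) we have $\Lambda_\rho\cap W_\sigma^\perp=\Lambda_\sigma+K'$. So the reduction of $\ov\Lambda_\rho$ along $W_\sigma$ is the orthogonal sum $\ov\Lambda_\sigma\oplus\mathsf V_{\sigma\rho}$. Let $\ov\phi$ be the reduction of $\phi\in\mathcal S_f(\ov\Lambda_\rho)$. For a form $u$ on $\Lambda_\rho$ and $a\in K'$, put
$$\ov u(a)=\int_{R/E_\rho}u|_{a+r+\Lambda_\sigma}\,dr.$$
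This is a Schwartz function on $\mathsf V_{\sigma\rho}$ with values in $E_\sigma$-invariant forms on $\Lambda_\sigma$. Define
$$T^g_{\sigma\rho}(\phi\otimes u)=\sum_{a\in\mathsf V_{\sigma\rho}(\Q)}\ov\phi(\,\cdot\,,a)\otimes\left(\omega(g)\,\ov{\mathsf Hu}\right)(a),$$
where $\mathsf H$ is the product in (\ref{heat}) at $\tau=i$, and $\omega(g)$ acts in the variable $a$.

To normalize measures, fix a flat Haar measure on each $W_\sigma/E_\sigma$. The space $(W_\rho+W_\sigma)/E_\rho$ is an extension of $W_\sigma/E_\sigma$ by $R/E_\rho$, and also of $(W_\rho+W_\sigma)/W_\rho$ by $W_\rho/E_\rho$. We require the two product measures to agree. The Poisson summation of Step 4 shows again that $T^g_{\sigma\rho}$ is a smooth chain map, including where $f_j=1$. The nonzero eigenvalues in the exponent are bounded below by a multiple of $\|g\|^{-2}$, so all derivatives have moderate growth in $g$.

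We check transitivity for $\sigma<\rho<\mu$. By the choice of the $w_j$, on $U_\sigma\cap U_\rho$ we have
\begin{equation}\label{span}
R=E_\sigma+\left\langle w_j\in W_\rho\smallsetminus\Lambda_\sigma\ :\ f_j=1\right\rangle.
\end{equation}
In $T^g_{\sigma\mu}$, the operators $\mathsf H_j$ of these vectors replace the theta series of $\mathsf V_{\sigma\mu}$ by that of its reduction along $R$. Since
$$K_\sigma\cap\Lambda_\mu\cap W_\rho^\perp=(K_\sigma\cap\Lambda_\rho)+(K_\rho\cap\Lambda_\mu),$$
this reduction is $\mathsf V_{\sigma\rho}\oplus\mathsf V_{\rho\mu}$. Each remaining $w_j$ lies in one of the two summands. By Fubini's theorem, $T^g_{\sigma\mu}=T^g_{\sigma\rho}T^g_{\rho\mu}$.

Now apply Lemma \ref{vanish} to smooth families of cochains $u(g)$, with all derivatives of moderate growth, such that $u(\gamma g)=\gamma u(g)$ for $\gamma\in\Gamma_P$. Here $\gamma$ acts on the factors $\mathcal S_f$. The transition maps preserve these conditions by the properties listed above, and the homotopies do not depend on $g$. So the constant family $1_P\otimes e^{-2\pi Q}s^*\zeta$ on the open stratum extends to such a cocycle. Its evaluation is a smooth function
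$$\Phi:\Gamma_P\backslash G\to H^{2p}(S,\C),$$
all of whose derivatives have moderate growth.

\begin{lemma}\label{compare}
$Z(\tau)=y^{-\rk H/4}\,\Phi(g_\tau)$.
\end{lemma}
\begin{proof}
We map the system $T'$ to the system $T^{g_\tau}$. Send forms on components outside $W_\sigma^\perp$ to zero. Translate a component (\ref{components}) by $-a$, so that its points of $P$ become a periodic subset of $\Lambda_\sigma$. Let $\phi\in\mathcal S_f(\ov\Lambda_\sigma)$ be the density of this subset along $W_\sigma$. Send a form $\psi$ on the component to $\phi\otimes u$, where $u$ is defined by
$$\int_{E_\sigma/(E_\sigma\cap H_\Z)}\psi(\,\cdot+e)\,de=y^{\kappa_\sigma-\rk H/4}\,e^{2\pi ixQ}\,(\sqrt y)^*u.$$
Here $(\sqrt y)^*$ is pullback by scaling, and $\kappa_\sigma=\frac14\dim\ov\Lambda_\sigma+\frac12\dim(W_\sigma/E_\sigma)$.

Compose $T'_{\sigma\rho}$ with this map. By (\ref{span}), only vectors orthogonal to $W_\rho+W_\sigma$ contribute, the form is integrated along $R$, and $P$ enters only through its density along $W_\rho+W_\sigma$. What remains is the sum over $\mathsf V_{\sigma\rho}$ in the definition of $T^{g_\tau}_{\sigma\rho}$. The rescaling carries $d_\tau$ and $\mathsf H_j$ to their values at $\tau=i$. The powers of $y$ agree because
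$$\kappa_\rho-\kappa_\sigma=\tfrac14\dim\mathsf V_{\sigma\rho}+\tfrac12\dim(R/E_\rho).$$
So we have a morphism of systems, which is multiplication by $y^{\rk H/4}$ at $\emptyset$.

It sends $\psi^\circ$ to $1_P\otimes e^{-2\pi Q}(s/\sqrt y)^*\zeta$. By scaling $s$, this is cohomologous to $1_P\otimes e^{-2\pi Q}s^*\zeta$. The uniqueness in Lemma \ref{vanish} finishes the proof.
\end{proof}\noindent
{\bf Step 6. Quasi-modularity.} The function $\Phi$ need not be an eigenfunction of the maximal compact subgroup. This is the source of the $E_2$ terms.

\begin{lemma}\label{borel}
Let $\Gamma\subset\Mp_2(\Z)$ have finite index. Let $\Phi$ be a smooth function on $\Gamma\backslash G$, all of whose derivatives have moderate growth. If $Z(\tau)=y^{-w/2}\Phi(g_\tau)$ is holomorphic, then $Z\in\QMod_w(\Gamma)$.
\end{lemma}
\begin{proof}
Consider the left invariant differential operators given by
$$\mathsf k=\begin{pmatrix}0&-i\\i&0\end{pmatrix},\qquad\mathsf l=\frac12\begin{pmatrix}1&-i\\-i&-1\end{pmatrix},\qquad\mathsf h=\mathsf k+2\,\mathsf l=\begin{pmatrix}1&-2i\\0&-1\end{pmatrix}.$$
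The first two are the usual weight and lowering operators. Holomorphy of $Z$ says that $\mathsf h\Phi=w\Phi$ at the points $g_\tau$. These points are dense in $\Gamma\backslash G$, since long closed horocycles equidistribute. So the equation holds everywhere. As $[\mathsf h,\mathsf l]=-2\,\mathsf l$, the function $\Psi=\mathsf l^j\Phi$ satisfies $\mathsf h\Psi=w'\Psi$ with $w'=w-2j$.

We claim that $\Psi=0$ if $w'<0$. For each $g$, the function $y^{-w'/2}\Psi(gg_\tau)$ is holomorphic. In the variable $\tau'=g\tau$, we can therefore write
$$|\Psi(gg_\tau)|=\mathrm{Im}(\tau')^{w'/2}\,|f(\tau')|$$
with $f$ holomorphic. On $\mathrm{Im}(\tau')\geq1$ the function $f$ has polynomial growth, and on the boundary line it is bounded independently of $g$. By Phragm\'en-Lindel\"of, it satisfies the same bound on the half-plane. Hence $\Psi$ tends to zero at the cusp, and likewise at every cusp. So $|\Psi|$ attains its maximum. But $\log|f|+\frac{w'}2\log\mathrm{Im}(\tau')$ is strictly subharmonic, so this maximum must be zero.

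Thus $\Phi_0=e^{-\mathsf l}\Phi$ is a finite sum. Since $\mathsf h=e^{\mathsf l}\,\mathsf k\,e^{-\mathsf l}$, we have $\mathsf k\Phi_0=w\Phi_0$. It follows that
$$y^{-w/2}\Phi_0(g_\tau)=\sum_j\frac{(-1)^j}{j!\,y^j}\left(y^{-(w-2j)/2}\,\mathsf l^j\Phi(g_\tau)\right)$$
transforms with weight $w$ and has moderate growth. The functions in parentheses are holomorphic, and the one with $j=0$ is $Z$.
\end{proof}\noindent
By Step 2 and Lemmas \ref{compare} and \ref{borel}, $Z$ is quasi-modular of weight $\rk H/2$ for $\Gamma_P$. By (\ref{asymp}), its Fourier coefficients are the classes $\NL_m$. This proves Theorem \ref{quasimod}.\qed

\section{Proof of Main Theorem}

\begin{proof}[Proof of Theorem \ref{main}]
On each component of $S$ where the $G_m$ do not all vanish, Assumptions A and B hold by Theorem \ref{gwnl} and Proposition \ref{assB}. By Theorem \ref{quasimod} and Lemma \ref{level}, the completed Noether-Lefschetz series is quasi-modular of weight $w$ for $\Gamma(8N)$. Theorem \ref{gwnl} then gives the same for
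$$q^{-c}\,\mathsf E(q)\sum_mG_m\,q^m.$$
The constant $c$ is the same on all relevant components, by Proposition \ref{coset}. We conclude with Proposition \ref{pullback}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ht}]
We use the following facts about $V_8$, collected in \cite[\S2.2]{ht}. It has eight singular fibers, which are translation scrolls ruled by lines. It has 64 sections of $\LL$-degree zero, and they meet each smooth fiber in the kernel $(\Z/8)^2$ of the polarization. It is a Calabi-Yau threefold, so it has no vector fields. Hence $w=4d-4$ and $\mathsf E(q)=\prod(1-q^j)^{8d}$, and it remains to find $c$ and $\Gamma_P$.

For $d=1$ we have $H=0$, so each of the 64 sections has $v=0$. The same is true of its pullback to a cover of any degree $d$. Therefore $P=H_\Z$ and $c=0$. Degrees are integers, so $H_\Z$ is even.

The sections trivialize $V^\vee/V$ away from $\Delta$. The local coinvariants of $V$ are torsion free, so the sequence
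$$0\to V\to V^\vee\to(\Z/8)^2\to0$$
is exact on all of $C$. Since $C$ is simply connected, $H^1(C,V)\to H^1(C,V^\vee)$ is surjective. By Lemma \ref{level}, $H_\Z$ is unimodular. Thus $\Gamma_P=\Mp_2(\Z)$. The coefficients are rational, so $\varphi\in\Q[E_2,E_4,E_6]_{4d-4}$.
\end{proof}

\begin{remark}
For a smooth Weierstrass model with $L$ nef, take $\LL$ to be the class of the zero section. Then $P=H_\Z$ is again even unimodular, and $c=-k$. So $q^{k/2}F_\beta(q)=\varphi(q)\,\eta(q)^{-12k}$, with $\varphi$ of level one and weight $6k-2$. This is the genus 0 case of the conjecture which motivates \cite{greer}, for all classes with $k>0$.
\end{remark}

\end{document}
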